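# All Discrete Quantum Groups with the Calabi–Yau Property in Dimension Two

Claude

*Autonomous unpublished manuscript*

**Abstract.** The compact quantum groups whose Hopf algebras are Calabi–Yau of dimension two are determined. They are exactly those which contain, as an open subgroup, the dual of a cocompact lattice of orientation-preserving motions of the Euclidean or the hyperbolic plane. In particular, the only such Hopf algebras without zero divisors are group algebras of surface groups.

*2020 Mathematics Subject Classification:* 20G42; 16E40; 46L67

## 1 Introduction

### 1.1 Background and context

In [Ma], Mang computed the first cohomology with trivial coefficients of the discrete duals of all unitary easy quantum groups. Behind that computation stands the question of how much cohomology knows about a quantum group. The Calabi–Yau property of [Gi], the algebraic form of Poincaré duality, is one of the motivations named there. It is known to hold in dimension three for the free orthogonal and the free symmetric quantum groups (see [CHT, BFG]). Le Clainche studied its behavior under extensions in [LC]. These results start from a quantum group and determine its cohomology.

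For groups, the converse direction is understood in dimension two. Eckmann, Müller and Linnell showed in [EM, EL] that Poincaré duality groups of dimension two are surface groups. Bowditch treated duality over a field in [Bo]. For Hopf algebras, classification results in dimension two such as [GZ] assume noetherianity and polynomial growth, which excludes even the surface groups of genus at least two. To my knowledge, no result was available for general discrete quantum groups. The proofs for groups work with elements, subgroups and curves, none of which a discrete quantum group need have.

The present article classifies the two-dimensional Calabi–Yau discrete quantum groups without any further assumption. The main idea is that Poincaré duality induces an ergodic flow with a spectral gap on the non-commutative boundary defined by the harmonic functions of finite energy. That forces the boundary to be a classical circle or a point. A separation argument shows that it can be a point only in the Euclidean case.

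Several tools are adapted from elsewhere. Boundaries of discrete quantum groups go back to Izumi [Iz], and the classical theory of functions of finite energy is in [So]. Section 5 is modeled on the theorem of Benjamini and Schramm [BS] that transient planar graphs of bounded degree carry non-constant harmonic functions of finite energy, though the proof is different. The amenable and non-amenable cases are separated as in [KK]. Further sources are named where they are used.

### 1.2 Main result

Call a group *planar* if it is a discrete cocompact group of orientation-preserving isometries of the Euclidean or the hyperbolic plane.

**Theorem.** *For any compact quantum group $G$ with Hopf $\ast$-algebra $A=\mathbb C[\widehat G]$ the following are equivalent.*

1. *$A$ is Calabi–Yau of dimension two.*
2. *$G$ has an open subgroup isomorphic to the dual of a planar group $\Gamma$. That is, there is a surjective morphism of Hopf $\ast$-algebras $A\to\mathbb C\Gamma$ whose kernel is generated by a central projection.*

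*In that case, let $\Gamma$ have genus $g$ and cone points of orders $m_1,\dots,m_r$, and let $I$ be the index of the subgroup. Then*
$$\dim H^1(\widehat G)=2g\qquad\text{and}\qquad \beta_1^{(2)}(\widehat G)=\frac1I\Big(2g-2+\sum_{i=1}^r\big(1-\tfrac1{m_i}\big)\Big).$$

**Corollary.** *If $A$ is Calabi–Yau of dimension two and has no projections other than $0$ and $1$, then $A$ is the group algebra of a closed orientable surface of genus $g\ge1$. In particular, $G$ is then determined by $\dim H^1(\widehat G)$.*

### 1.3 Structure of the article

- Section 2 recalls the Calabi–Yau property, open subgroups and functions on the discrete dual.
- Section 3 expresses Poincaré duality in terms of cochains.
- Section 4 finds the open subgroup when a non-constant harmonic function of finite energy exists.
- Section 5 gives a criterion for the existence of such a function.
- Section 6 contains the case distinctions and the proof of the main result.

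### 1.4 Notation

$\operatorname{Tr}$ is the usual and $\operatorname{tr}$ the normalized trace. The letters $c,C$ also denote positive constants which may change from line to line. We use freely that $\|\varphi(x)-\varphi(y)\|_2\le\operatorname{Lip}(\varphi)\|x-y\|_2$ for self-adjoint elements of a tracial von Neumann algebra.

## 2 Quantum groups and their cohomology

See [NT] for the general theory. Let $G$ be a compact quantum group and $A=\mathbb C[\widehat G]$, with counit $\epsilon$, antipode $S$ and Haar state $h$. A representation $\beta$ is a unitary $u^\beta\in B(H_\beta)\otimes A$, with dimension $d_\beta$ and character $\chi_\beta$. We write $\mathrm{Irr}$ for the set of irreducible ones and $\mathbf 1$ for the trivial one.

### 2.1 The Calabi–Yau property

$A$ is *Calabi–Yau of dimension two* if it has a finite resolution by finitely generated projective bimodules and if $\operatorname{Ext}^i_{A^e}(A,A^e)$ vanishes for $i\ne2$ and is the bimodule $A$ for $i=2$.

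Say that $G$ *satisfies duality* if the following hold:

- the trivial right module has a resolution of length two by finitely generated projective modules;
- $H^i(A,A):=\operatorname{Ext}^i_A(\mathbb C,A)$ vanishes for $i\neq 2$ and is the trivial left module for $i=2$.

By [BZ] and [WYZ, Section 2], $A$ is Calabi–Yau of dimension two if and only if $G$ satisfies duality and $S^2$ is inner.

**Lemma 2.1.** *$A$ is Calabi–Yau of dimension two if and only if $G$ is of Kac type and satisfies duality.*

*Proof.* The eigenvalues of $S^2$ on the coefficients of $V\in\mathrm{Irr}$ are the quotients of the eigenvalues of the Woronowicz matrix of $V$. Each of these matrices has an eigenvalue $\le 1$. If $G$ is not of Kac type, tensor powers provide arbitrarily large eigenvalues. Then $S^2$ is unbounded for a $C^*$-norm and thus not inner. ∎

### 2.2 Open subgroups

A closed subgroup $H$, given by $\pi\colon A\to\mathbb C[\widehat H]$, is *open* if $\ker\pi=(1-e)A$ for a central projection $e$ (cf. [KKS]). Its *index* is $1/h(e)$. Being open is transitive.

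**Lemma 2.2.** *Let $H$ be open in $G$.*

(a) *$G$ and $H$ have the same cohomology with trivial and with regular coefficients. One satisfies duality if and only if the other does.*

(b) *$h(e\,\cdot)/h(e)$ is the Haar state of $H$. If $H$ is of Kac type, so is $G$.*

*Proof.* (a) We have $A=eA\times(1-e)A$, and the trivial module belongs to the first factor.

(b) The projection $(\mathrm{id}\otimes\pi)\Delta(e)$ dominates $e\otimes1$ and has the same image under $h\otimes\mathrm{id}$. So the two are equal and $h(e\,\cdot)$ is invariant.

If $H$ is of Kac type, the modular group $x\mapsto f_{it}*x*f_{it}$ of $h$ is therefore trivial on $eA$. By continuity the Woronowicz characters satisfy $f_{it}(e)=1$. Applying $\epsilon$ gives $f_{2it}=\epsilon$. ∎

### 2.3 Functions on the discrete dual

**Assumptions 2.3.** Until Section 6.5, $G$ is of Kac type and satisfies duality. In particular, $A$ is infinite-dimensional.

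A *function* is an element $f$ of the $\ast$-algebra $\mathcal F=A^*=\prod_{V\in\mathrm{Irr}}B(H_V)$. We put $f_\beta=(\mathrm{id}\otimes f)(u^\beta)$ for any representation $\beta$. Central functions are scalar functions on $\mathrm{Irr}$. Let $\mathcal F_c$ consist of the finitely supported functions, and let $\delta=h$ be the indicator function of $\mathbf 1$.

There are two commuting actions, $(f\cdot a)(x)=f(ax)$ and $(a\cdot f)(x)=f(xa)$. The second is called *translation*. In matrix form,
$$f_{\beta\otimes V}=\sum e_{ij}\otimes(f\cdot u^\beta_{ij})_V,\qquad f_{V\otimes\beta}=\sum(u^\beta_{ij}\cdot f)_V\otimes e_{ij}.$$

The trace $\psi=\sum_Vd_V\operatorname{Tr}_V$ defines the spaces $\ell^p$ and satisfies
$$\psi(f\cdot a)=\psi(a\cdot f)=\epsilon(a)\psi(f),\qquad\psi((f\cdot a)g)=\psi(f(g\cdot Sa)).\tag{2.1}$$
On $\ell^2$ both actions are the regular representation. The map $a\mapsto\delta\cdot a$ identifies the right module $A$ with $\mathcal F_c$, and $\epsilon$ with $\psi$.

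The right ideal $\ker\epsilon$ has finitely many generators. They lie in the algebra generated by the coefficients of some self-conjugate representation $u$. The indicator function of the summands of all $u^{\otimes n}$ is then killed by $\ker\epsilon$, hence constant. So $u$ generates $A$.

We choose $u$ with self-adjoint entries and with at least $d/2$ trivial summands, where $d=d_u$. The elements $u_{ij}-\delta_{ij}$, denoted $x_k$, generate $\ker\epsilon$ as a left and as a right ideal. Join $V,V'\in\mathrm{Irr}$ if $V'\subset u\otimes V$, and let $|V|$ be the distance from $\mathbf 1$. Let $A_{\le n}$ be spanned by the coefficients of all $V$ with $|V|\le n$.

Put $P_\beta f=f\cdot\chi_\beta/d_\beta$, $P=P_u$ and $L=1-P$. On $\ell^2$ we have $0\le P\le 1$, and $L$ is injective. On central functions $P$ is a Markov operator whose non-zero transition probabilities are at least $d^{-2}$. The central density $\rho_n=P^n\delta$ attains its maximum $p_n$ at $\mathbf 1$, and $p_n$ decreases.

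We have $P^n=\sum_\beta\rho_n(\beta)d_\beta^2P_\beta$ and, by (2.1), $\sum_\beta d_\beta^2P_\beta f=\psi(f)1$. Hence
$$P^nf\le p_n\,\psi(f)1\qquad\text{for }f\ge0.\tag{2.2}$$

We call $\widehat G$ *transient* if $\sum p_n<\infty$, and *amenable* if $\|P\|=1$ on $\ell^2$. In the amenable case the central unit vectors $\xi_n=\rho_n/\|\rho_n\|_2$ are asymptotically invariant under both actions. A limit point $m$ of the states $\psi(\xi_n^2\,\cdot)$ is then a tracial state on $\ell^\infty$ which satisfies (2.1).

A morphism $\pi$ from $A$ onto a group algebra $\mathbb C\Gamma$ defines projections $1_\gamma\in\mathcal F$ by $(\mathrm{id}\otimes\pi)(u^V)=\sum_\gamma(1_\gamma)_V\otimes\gamma$.

**Lemma 2.4.** *If the projection $1_1$ of the neutral element is finitely supported, then $\widehat\Gamma$ is open in $G$.*

*Proof.* By Schur orthogonality, $1_1=h(y\,\cdot)$ with $y=\sum_Vd_V(\operatorname{Tr}\otimes\mathrm{id})(((1_1)_V\otimes1)u^{V*})$. Here $\pi(y)=\psi(1_1)1$. The functional $1_1$ vanishes on $\ker\pi$ and $h$ is a faithful trace. So $y$ annihilates $\ker\pi$ on both sides, and $e=y/\psi(1_1)$ is as required. ∎

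## 3 Poincaré duality in terms of cochains

A $k$-cochain is a linear map $A^{\otimes k}\to\mathcal F$. Equivalently, it is a family of operators $c_{\beta_1,\dots,\beta_k,V}$ on $H_{\beta_1}\otimes\dots\otimes H_{\beta_k}\otimes H_V$. Cochains of equal degree are multiplied componentwise. A cochain is called finitely supported, or $\ell^p$, if all its values are.

A function $f$ gives the 1-cochains $f_0=1\otimes f_V$ and $f_1=f_{\beta\otimes V}$. It also gives the 2-cochains $f_0$, $f_1$ and $f_2=f_{\alpha\otimes\beta\otimes V}$. A 1-cochain $\eta$ gives the 2-cochains
$$\eta_{10}=1\otimes\eta_{\beta,V},\qquad\eta_{20}=\eta_{\alpha\otimes\beta,V},\qquad\eta_{21}=\eta_{\alpha,\beta\otimes V}.$$
The differential and the cup product are
$$\partial f=f_1-f_0,\qquad\partial\eta=\eta_{20}-\eta_{21}-\eta_{10},\qquad\eta\cup\zeta=\eta_{21}\zeta_{10}.$$
One has $\partial(f_1\eta)=f_2\,\partial\eta+\partial f\cup\eta$. Any 1-cocycle $\eta$ equals $\partial f$ for $f_V=\eta_{V,\mathbf 1}$.

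$G$ acts on each component $B(H_\beta)$ by $\operatorname{ad}(c)=u^{\beta*}(c\otimes1)u^\beta$, and this action commutes with $\partial$. The map $E=(\mathrm{id}\otimes h)\operatorname{ad}$ is the trace-preserving expectation onto the intertwiners. As $G$ is of Kac type, partial traces of intertwiners are intertwiners.

### 3.1 An invariant fundamental cycle

By duality, $\epsilon$ induces an isomorphism $H^2(A,A)\to H^2(A,\mathbb C)$ of one-dimensional spaces. So there are a 2-cocycle $\Omega\colon A\otimes A\to A$ and a 2-cycle $Z\in A\otimes A$ with $\epsilon(\Omega(Z))=1$.

Then $\int c:=\psi(c(Z))$ identifies $H^2(A,\mathcal F_c)$ with $\mathbb C$. There are finitely many operators $Z_{\alpha,\beta}$ on $H_\alpha\otimes H_\beta$ with
$$c(Z)_V=\sum_{\alpha,\beta}(\operatorname{Tr}\otimes\operatorname{Tr}\otimes\mathrm{id})\big((Z_{\alpha,\beta}\otimes1)c_{\alpha,\beta,V}\big).$$

**Lemma 3.1.** *After replacing $G$ by an open subgroup, the $Z_{\alpha,\beta}$ can be chosen to be self-adjoint intertwiners.*

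*Proof.* $G$ acts on the line $H^2(A,\mathcal F_c)$. So there is a group-like $o\in A$ with $(\int\otimes\,\mathrm{id})\operatorname{ad}(c)=(\int c)\,o$ for all finitely supported 2-cocycles $c$. Taking adjoints preserves cocycles and coboundaries and commutes with $\operatorname{ad}$. Hence $o=o^*$.

For any representation $\gamma$,
$$\operatorname{ad}(c)_{\alpha,\beta,V\otimes\gamma}=u^{\gamma*}\,(\operatorname{ad}\otimes\mathrm{id})(c_{\alpha,\beta,V\otimes\gamma})\,u^\gamma .$$
Since $\int$ is translation invariant, integrating gives $1\otimes o=u^{\gamma*}(1\otimes o)u^\gamma$. So $o$ is central, and $(1+o)/2$ defines an open subgroup. The isomorphism of Lemma 2.2(a) is given by pulling back cochains, so it is equivariant for that subgroup. We may therefore assume $o=1$.

Now $\int\circ E$ agrees with $\int$ on cocycles, and it is given by the intertwiners $E(Z_{\alpha,\beta})$. Their real and imaginary parts again define cycles. One of the two pairs non-trivially with $\Omega$. ∎

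From now on $Z$ is chosen in this way.

### 3.2 Trace properties

For a 2-cochain $c$ let $Jc$ be the central function $V\mapsto\operatorname{tr}(c(Z)_V)$. Then $\int c=\psi(Jc)$, and in the amenable case $m(c(Z))=m(Jc)$.

The operator $Z\otimes1$ commutes with all $f_0$, $f_2$ and $\eta_{20}$, and its partial trace over $\alpha$ is a scalar. Thus
$$J[f_0,c]=J[\eta_{20},c]=0,\qquad J([\eta,\zeta]_{10})=0.\tag{3.1}$$

For a 1-cochain $\omega$ with $J\partial\omega\in\ell^1$ put $\oint\omega=\psi(J\partial\omega)$. This vanishes if $\omega$ is $\ell^1$, because $Z$ is a cycle.

**Lemma 3.2.** (a) *If $\eta,\zeta$ are $\ell^2$ cocycles, then $\int\eta\cup\zeta=-\int\zeta\cup\eta$. In the amenable case the same holds for bounded cocycles, with $m$ in place of $\psi$.*

(b) *If $f$ is bounded and $\partial f$ and $\omega$ are $\ell^2$, then $\oint(f_1\omega-\omega f_0)=0$.*

*Proof.* (a) We have $\partial(\eta\zeta)=\eta_{21}\zeta_{10}+\eta_{10}\zeta_{21}$. Since $\zeta_{21}=\zeta_{20}-\zeta_{10}$, (3.1) gives $J(\eta_{10}\zeta_{21})=J(\zeta_{21}\eta_{10})$.

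(b) We have $f_1\omega-\omega f_0=(\partial f)\omega+[f_0,\omega]$, and the first term is $\ell^1$. By (3.1),
$$J\partial[f_0,\omega]=-J[f_1,\omega_{21}]=-J[f_1-f_0,\omega_{21}].$$
So $\oint[f_0,\omega]$ is defined and is continuous in $\omega$. It vanishes for finitely supported $\omega$. ∎

### 3.3 Flows and their dual cochains

A *flow* is a family $F=(F_k)$ of functions. Its *divergence* is $\operatorname{div}F=\sum_kF_k\cdot x_k$.

The left action on $H^2(A,A)$ is trivial, so $x_k\Omega=\partial r_k$ for linear maps $r_k\colon A\to A$. The *dual cochain* of $F$ is $F^\sharp(a)=\sum_kF_k\cdot r_k(a)$. It satisfies
$$\partial F^\sharp=(\operatorname{div}F)\cdot\Omega .$$

Call $f$ *harmonic* if $Lf=0$. Put $|\nabla f|^2=(\operatorname{tr}_u\otimes\mathrm{id})(\partial f^*\,\partial f)$.

**Lemma 3.3.** (a) *There is $y\in A$ with $\epsilon(y)=1$ such that $\int\partial f\cup F^\sharp=-\psi((f\cdot y)\operatorname{div}F)$ for all functions $f$ and all finitely supported flows $F$.*

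(b) *Let $f$ be harmonic and $F_k=f^*\cdot x_k$. Then $F^\sharp$ is a cocycle. If $\partial f$ is $\ell^2$, then $\int\partial f\cup F^\sharp=-d\,\psi(|\nabla f|^2)$. In the amenable case the same holds for bounded $\partial f$, with $m$ in place of $\psi$.*

*Proof.* (a) We have $0=\int\partial(f_1F^\sharp)=\int\partial f\cup F^\sharp+\int f_2\,((\operatorname{div}F)\cdot\Omega)$. By (2.1) the last term is $\psi((f\cdot y)\operatorname{div}F)$ for a fixed $y$. Taking $f=1$ shows $\epsilon(y)=\epsilon(\Omega(Z))=1$.

(b) Since $\sum x_k^2=2d-2\chi_u$, we have $\operatorname{div}F=2dLf^*=0$.

Let $T$ be $\psi$ or $m$. Using (2.1) alone, $T((\partial f\cup F^\sharp)(Z))$ can be rewritten as $\sum_kT((f\cdot y_k)F_k)$, with $y_k\in\ker\epsilon$ independent of $T$, $f$ and $F$. Part (a) identifies $y_k=-ySx_k$. The sum therefore equals
$$-\sum_k T((f\cdot Sx_k)F_k)-T((f\cdot(y-1))\operatorname{div}F).$$
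The second term vanishes, and $F_k=(f\cdot Sx_k)^*$. ∎

## 4 Harmonic functions of finite energy

### 4.1 The boundary

Let $\widehat G$ be transient. The *energy* of $f$ is $\mathcal E(f)=\psi(|\nabla f|^2)$. It equals $2\langle Lf,f\rangle$ on $\ell^2$. The functions of finite energy form a Hilbert space $D$ with squared norm $|f(\mathbf 1)|^2+\mathcal E(f)$. A sequence of bounded energy which converges pointwise converges weakly in $D$.

Let $D_0$ be the closure of $\mathcal F_c$, and let $HD$ be the subspace of harmonic functions. By transience, $|f(\mathbf 1)|^2\le C\mathcal E(f)$ on $D_0$. Projecting with respect to $\mathcal E$ therefore gives $D=D_0\oplus HD$. The harmonic part of $f$ is $Hf=\lim P^nf$, because $P^n\to0$ strongly on $D_0$. In particular, $H$ preserves boundedness.

Truncation shows that the $\ast$-algebra $D\cap\ell^\infty$ is dense in $D$. It carries the tracial state $\nu(f)=\lim\psi(\rho_nf)=Hf(\mathbf 1)$. Let $M$ be the von Neumann algebra of the GNS representation $\iota$ of $\nu$.

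The subspace $D_0\cap\ell^\infty$ is an ideal, so $\iota$ kills it. For bounded harmonic $f$ we have $P(f^*f)=f^*f+|\nabla f|^2$, whence
$$\|\iota f\|_2^2=|f(\mathbf 1)|^2+\sum_n\psi(\rho_n|\nabla f|^2).$$
The function $\sum\rho_n$ is bounded and strictly positive. So $\iota$ extends to a bounded map $D\to L^2(M)$ with dense image and kernel $D_0$. By truncation and weak convergence, $\iota(\varphi(f))=\varphi(\iota f)$ for self-adjoint $f\in D$ and Lipschitz $\varphi$. We regard $HD$ as a subspace of $L^2(M)$.

**Lemma 4.1.** *The form $\tau(f,g)=\int\partial f\cup\partial g$ on $D$ has the following properties.*

(a) *It is bounded, antisymmetric and real on self-adjoint elements. It vanishes if $f\in D_0+\mathbb C$, and it identifies $HD/\mathbb C$ with its dual.*

(b) *For self-adjoint $f\in D$ and Lipschitz $\varphi$ one has $\tau(\varphi(f),f)=0$.*

*Proof.* (a) Antisymmetry is Lemma 3.2(a). The identity $J(\eta_{10}\zeta_{21})=J(\zeta_{21}\eta_{10})$ from its proof and $Z=Z^*$ give reality. We have $\tau(f,g)=\oint f_1\partial g$, which vanishes for $f\in\mathcal F_c$.

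By Lemma 3.3(b), each $f\in HD$ admits $g\in D$ with $\mathcal E(g)\le C\mathcal E(f)$ and $\tau(f,g)=-d\,\mathcal E(f)$. So the operator defined by $\tau$ and its transpose are both bounded below.

(b) For bounded $f,g,k$ we have $\partial(fg)=f_1\partial g+(\partial f)g_0$. Lemma 3.2(b) then gives
$$\tau(k,fg)=\tau(kf,g)+\tau(gk,f).$$
Hence $\tau(f^i,f^j)=\frac j{i+j}\tau(1,f^{i+j})=0$. Now approximate $\varphi$ by polynomials with bounded Lipschitz constants on the spectrum. Then approximate a general $f$ by its truncations. ∎

**Proposition 4.2.** *If $HD\ne\mathbb C$, there is a bounded $z\in HD$ which is a unitary generator of $M$ and satisfies $\operatorname{ad}(z)=z\otimes\gamma$ for a group-like $\gamma\in A$. The functions $H(z^n)$ and their adjoints span a dense subspace of $HD$.*

*Proof.* *Step 1. The generator.* Let $L^2_0=L^2(M)\ominus\mathbb C$. By Lemma 4.1(a) there is a bounded map $K\colon L_0^2\to HD\cap L^2_0$ with
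$$\tau(g,Kk)=\nu(gk)\qquad\text{for all }g\in D.$$
It is injective and real, and its range is dense in $HD\cap L_0^2$ for the energy norm. As an operator on $L_0^2$ it is skew-adjoint.

So $\Theta=K^{-1}\oplus0$ is skew-adjoint on $L^2(M)$. Its kernel is $\mathbb C$, and $0$ is isolated in its spectrum.

*Step 2. The flow.* Let $t\in\mathbb R$, let $0\le k\in M$, and put $f=(1-t\Theta)^{-1}k$. By Lemma 4.1(b), $\nu(f_-\Theta f)=\tau(f_-,f)=0$. Thus $-\|f_-\|_2^2=\nu(f_-k)\ge0$, that is, $f\ge0$.

The same argument applies to matrices over $\mathcal F$, with $\tau\otimes\operatorname{tr}$ and $\nu\otimes\operatorname{tr}$. So the resolvents are unital and completely positive. Hence so are the maps $e^{t\Theta}=\lim_n(1-t\Theta/n)^{-n}$. Since these form a group, they are automorphisms of $M$.

*Step 3. The circle.* The flow $e^{t\Theta}$ is ergodic. So its spectrum equals its Connes spectrum, which is a closed subgroup of $\mathbb R$ [Co, Section 2.2]. That subgroup is discrete and non-zero, say $c\mathbb Z$.

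By ergodicity the eigenspace of $\Theta$ for $ic$ is spanned by a unitary $z\in M$, and the one for $inc$ is spanned by $z^n$. The density claim follows from Step 1. The real and imaginary parts of $z\in HD$ are the harmonic parts of their own truncations. So $z$ is a bounded function.

*Step 4. Equivariance.* For $\varphi\in\mathcal F_c$ the operator $\operatorname{ad}_\varphi=(\mathrm{id}\otimes\varphi)\operatorname{ad}$ is bounded on $HD$ and on $L^2(M)$. Because $Z$ consists of intertwiners, $\tau(\operatorname{ad}_\varphi f,g)=\tau(f,\operatorname{ad}_{\varphi\circ S}g)$. The same holds for the form $\nu(fg)$. So all $\operatorname{ad}_\varphi$ commute with $K$ and preserve $\mathbb Cz$. ∎

### 4.2 The open subgroup

**Proposition 4.3.** *If $\widehat G$ is transient and $HD\neq\mathbb C$, then $G$ has an open subgroup which is a group dual.*

*Proof.* *Step 1.* Applying $\mathrm{id}\otimes f$ to $(z\otimes1)u^V=u^V(z\otimes\gamma)$ gives $zf=(\gamma\cdot f)z$ for any function $f$. Translations preserve $HD$ and $\ell^\infty$, and $M$ is commutative. So $\gamma\cdot f=f$ for bounded $f\in HD$, and by density for all $f\in HD$.

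Let $G'$ be the closed subgroup with algebra $A'=A/(\gamma-1)$. The translation action on $HD$ factors through $A'$, and hence so does each functional $f\in HD$. Since $\operatorname{ad}H(z^n)=H(z^n)\otimes\gamma^n$, each $f\in HD$ is a central function on the dual of $G'$.

*Step 2.* Let $V,\beta$ be irreducible representations of $G'$, and let $f\in HD$. The translates of $f$ are central, so $f_{V\otimes\beta}$ lies in $1\otimes B(H_\beta)$. It is also an intertwiner, because $f$ is central. So it is a scalar.

This means $u^\beta_{ij}\cdot f=\delta_{ij}T_\beta f$ for an operator $T_\beta$. Clearly $T_\beta T_{\beta'}=T_{\beta''}$ whenever $\beta''\subset\beta\otimes\beta'$. So the $T_\beta$ induce a group $\Gamma$ of operators on $HD/\mathbb C$. The rule $u^\beta_{ij}\mapsto\delta_{ij}T_\beta$ defines a morphism $\pi$ from $A$ onto $\mathbb C\Gamma$.

*Step 3.* The map $f\mapsto(f\cdot x_k)_k$ embeds $HD/\mathbb C$ equivariantly into a finite multiple of $\ell^2$. Let $\xi$ be a unit vector in the image and put $\theta(a)=\langle a\cdot\xi,\xi\rangle$.

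Approximating $\xi$ by finitely supported vectors shows $\|\theta_V\|\to0$ as $|V|\to\infty$. On the other hand $\theta$ factors through $\pi$, so $\theta1_1=1_1$. Hence $1_1$ is finitely supported, and Lemma 2.4 applies. ∎

## 5 Separated flows

On a planar graph, two flows to infinity which stay apart produce a non-constant harmonic function of finite energy. In the quantum case they have to be kept apart by *central* projections. Two base points are used to obtain enough of those.

### 5.1 Frames and regions

A *frame* is a sequence $(\alpha_j)$ in $\mathrm{Irr}$, possibly constant. Let $\mathcal N$ be the tracial ultraproduct of the $B(H_{\alpha_j})$ along a fixed free ultrafilter. We now let functions and cochains have components in $B(H)\otimes\mathcal N$, and we include the trace of $\mathcal N$ in $\psi$ and $J$. Lemmas 3.2 and 3.3(a) hold with the same proofs.

A function is *equivariant* if each component is represented by intertwiners of $V\otimes\alpha_j$, and likewise for cochains. The expectation $E$ onto the equivariant cochains commutes with $\partial$. The operator $P$ preserves equivariance. Partial traces of equivariant functions over $V$ are scalars, since the $\alpha_j$ are irreducible. So (2.2) holds for equivariant $f$.

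A *pair* for $\alpha_j$ is $(V,W)\in\mathrm{Irr}^2$ with $W\subset V\otimes\alpha_j$. The distance of two pairs is the larger of the distances of their entries. A *region* $U$ is a sequence of sets of pairs. Its isotypic projections define a projection $1_U$, which is central among the equivariant functions.

If $U,U'$ have distance greater than $r$, then $(1_U)_0(1_{U'})_1$ vanishes in all components $(\beta,V)$ with $|\beta|\le r$. Indeed, a non-zero product requires $V'\subset\beta\otimes V$ and $W'\subset\beta\otimes W$ for some $(V,W)\in U$ and $(V',W')\in U'$.

Say that $f$ is *supported in* $U$ if $f=1_Uf1_U$. Then for $a\in A_{\le r}$ the function $f\cdot a$ is supported in the $r$-neighborhood of $U$.

### 5.2 The criterion

Call a flow $F$ *escaping* if it is $\ell^2$ and if $\operatorname{div}F$ is finitely supported and equivariant with $\psi(\operatorname{div}F)\ne0$.

**Proposition 5.1.** *Let $\widehat G$ be transient. There is $R_0$ with the following property. If, in some frame, two regions $U^\pm$ at distance greater than $R_0$ support escaping flows $F^\pm$, then $HD\neq\mathbb C$.*

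*Proof.* *Step 1. A function with non-zero flux.* Normalize $\psi(\operatorname{div}F^\pm)=1$. Since $\ker\epsilon=\sum Ax_k$, there is a finitely supported flow $F^0$ with $\operatorname{div}F^0=\operatorname{div}F^+-\operatorname{div}F^-$. So
$$E\big((F^+-F^--F^0)^\sharp\big)=\partial f$$
for an equivariant function $f$ of finite energy.

Let $Z_{\alpha,\beta}=0$ unless $|\alpha|+|\beta|\le r$. Let $\kappa$ be the projection of the $R_0/2$-neighborhood of $U^+$. Let the *gap* $N$ consist of the pairs whose distance from $U^+$ differs from $R_0/2$ by at most $r$.

Call a function $k$ *flat* if $(1_N)_0\,\partial k=0=\partial k\,(1_N)_0$ in all components with $|\beta|\le r$ and $V\notin X$. Here $X$ is a fixed finite set outside which these components of $F^{0\sharp}$ vanish.

In the components used by $\int$ we have $\partial\kappa\cup\eta=(\kappa_2-\kappa_1)(1_N)_0\,\eta_{10}$. So for flat $k$ the *flux*
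$$\Phi(k)=\int\partial\kappa\cup\partial k=\oint\kappa_1\partial k$$
is a finite sum over $X$.

The components of $F^{\pm\sharp}$ with $|\beta|\le r$ involve only finitely many fixed elements of $A$. So if $R_0$ is large, $(1_N)_0$ annihilates them on both sides, and $f$ is flat. If $R_0$ is large, $\kappa\cdot y$ also acts as $1$ on $U^+$ and as $0$ on $U^-$. Since $Z$ and $\kappa$ are equivariant, $E$ can be dropped under the integral. Lemma 3.3(a) gives
$$\Phi(f)=-\int\partial\kappa\cup F^{0\sharp}=\psi((\kappa\cdot y)\operatorname{div}F^0)=1 .$$
Passing to the real or the imaginary part, we get a self-adjoint, flat, equivariant $f$ of finite energy with $\Phi(f)\ne0$.

*Step 2. Its harmonic part.* Suppose $HD=\mathbb C$. Then the harmonic part of $f\in D\otimes L^2(\mathcal N)$ is the constant $\lim(P^nf)(\mathbf 1)$. This is a scalar by equivariance. Subtracting it, we may assume $f\in D_0\otimes L^2(\mathcal N)$.

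Let $\varphi$ be bounded and Lipschitz with $\varphi(0)=0$. By finitely supported approximation, $\varphi(f)$ lies in $D_0\otimes L^2(\mathcal N)$. It is also flat. Indeed, $(1_N)_0$ commutes with $f_0$, and in the relevant components $(1_N)_0f_1=(1_N)_0f_0=f_1(1_N)_0$.

Let $k,k'$ be two functions of this form. They commute with $\kappa$, so Lemma 3.2(b) gives
$$\Phi(kk')=\oint k_1\kappa_1\partial k'+\oint k_1'\kappa_1\partial k .$$
The first term equals $\int\partial k\cup(\kappa_1\partial k')+\int k_2(\partial\kappa\cup\partial k')$. This expression is continuous in $k\in D\otimes L^2(\mathcal N)$ and vanishes for finitely supported $k$. So it is zero, and by symmetry $\Phi(kk')=0$.

If $\varphi$ vanishes near $0$, then $\varphi(f)$ is such a product. Letting $\varphi$ tend to the identity locally uniformly gives $\Phi(f)=0$, a contradiction. ∎

### 5.3 Constructing flows

For a region $U$ and equivariant $f$ put $P_Uf=1_UP(1_Uf)$. Since $1_U$ is central, $0\le P_Uf\le Pf$ if $f\ge0$.

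Let $\sigma\ge0$ be equivariant, finitely supported and supported in $U$, with $\psi(\sigma)=1$. In the transient case $g=\sum_nP_U^n\sigma$ is bounded by (2.2), and $1_ULg=\sigma$.

**Lemma 5.2.** *Let $s$ be equivariant with $P_Us=s$ and $\psi(s\sigma)\ne0$. If $(\partial s)g_0$ and $s_0\,\partial g$ are square-summable in the components $(u,V)$, then the $1$-neighborhood of $U$ supports an escaping flow.*

*Proof.* Put $F_{ij}=(s\cdot u_{ij})g-s(g\cdot u_{ij})$. These are the matrix entries of $(\partial s)g_0-s_0\partial g$. Orthogonality of $u$ gives
$$\sum_{i,j} F_{ij}\cdot u_{ij}=s(g\cdot\chi_u)-(s\cdot\chi_u)g=-\sum_i F_{ii}.$$
So $\operatorname{div}F=2d\,((Ls)g-sLg)=-2d\,s\sigma$. ∎

## 6 Case distinctions

### 6.1 The non-amenable case

**Proposition 6.1.** *If $\widehat G$ is not amenable, then it is transient and $HD\neq\mathbb C$.*

*Proof.* Transience follows from $\|P\|<1$.

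*Step 1. The regions.* For $\frac12\le\lambda<1$ put $G_\lambda=\sum\lambda^n\rho_n$. Its values at adjacent vertices differ by a factor of at most $2d^2$. So there is $\varepsilon>0$ such that, in any constant frame $\alpha$, the regions
$$U^+_\lambda=\{G_\lambda(W)<\varepsilon G_\lambda(V)\},\qquad U_\lambda^-=\{G_\lambda(V)<\varepsilon G_\lambda(W)\}$$
have distance greater than $R_0+2$.

Let $\xi=((1-\lambda)G_\lambda)^{1/2}$, a unit vector in $\ell^2$. In the frame $\alpha$ we have $\psi(\xi(V)\xi(W))=\langle\chi_\alpha\cdot\xi,\xi\rangle/d_\alpha$. The dimension-weighted average of this over $\alpha\subset u^{\otimes k}$ is at most $\|P\|^k$. For large $k$ we thus find one $\alpha$ and a sequence $\lambda\to1$ along which
$$\psi(\xi(V)\xi(W))\le\sqrt\varepsilon/2.$$
We may assume that $U^\pm_\lambda$ converge pointwise to regions $U^\pm$.

*Step 2. Survival.* Let $\sigma_\lambda=1_{U_\lambda^+}\delta(V)$ and $g_\lambda=\sum\lambda^nP^n_{U_\lambda^+}\sigma_\lambda$. The function
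$$k=g_\lambda-G_\lambda(V)+G_\lambda(W)/\varepsilon$$
is bounded and is positive outside $U^+_\lambda$. On $U^+_\lambda$ it satisfies $(1-\lambda P)k\ge0$. So $k\ge0$. Consequently,
$$(1-\lambda)\psi(g_\lambda)\ge1-\psi\big(\min(\xi(V)^2,\xi(W)^2/\varepsilon)\big)\ge\tfrac12 .$$

The numbers $\psi(P^n_{U_\lambda^+}\sigma_\lambda)$ are at most $1$ and decrease in $n$. So in the limit $\sigma=\delta(V)$ is supported in $U^+$, and $\psi(P^n_{U^+}\sigma)\ge\frac12$ for all $n$.

*Step 3. The flows.* The decreasing limit $s=\lim P_{U^+}^n1$ is bounded and satisfies $\psi(s\sigma)\ge\frac12$. Moreover $g\in\ell^2$, since $\|P_{U^+}\|<1$. So Lemma 5.2 applies to $U^+$. Exchanging $V$ and $W$, it applies to $U^-$. Proposition 5.1 completes the proof. ∎

### 6.2 Harmonic cocycles

Let $A$ be represented on a Hilbert space $\mathcal H$, and let $\varpi_V\in B(H_V\otimes\mathcal H)$ be the image of $u^V$. A *cocycle* is a family of operators $b_V\colon H_V\otimes\mathcal H\to H_V$, natural in $V$, with
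$$b_{\beta\otimes V}=b_\beta\varpi_V+b_V.$$
It is a row of functions, its *coordinates*. This is the matrix form of a 1-cocycle with values in a unitary right module. It is *harmonic* if $(\operatorname{tr}\otimes\mathrm{id})b_u=0$, in which case its coordinates are harmonic functions.

If $\widehat G$ is amenable, a non-zero harmonic cocycle exists, by the argument known for groups (see [Sh]). Take $\xi_n\in\ell^2$ with $L$-spectrum in $(0,1/n]$ and $\mathcal E(\xi_n)=1$. Then $a\mapsto(\xi_n\cdot(a-\epsilon(a)))_n$ is such a cocycle in the ultrapower of $\ell^2$.

Put $q(\beta)=\operatorname{tr}(b_\beta b_\beta^*)$. The *covariance* $C^\beta=(\operatorname{tr}\otimes\mathrm{id})(b_\beta^*b_\beta)$ is a positive operator on $\mathcal H$ of trace $q(\beta)$. Its use follows Erschler and Ozawa [EO]. Part (c) below is a criterion of Lamperti's type [La].

**Lemma 6.2.** (a) *The function $\sqrt q$ on $\mathrm{Irr}$ is Lipschitz with constant $\sqrt{d\,q(u)}$.*

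*Now let $b$ be harmonic with $q(u)=1$.*

(b) *$Pq=q+1$. The operators $C^{u^{\otimes k}}/k$ converge in Hilbert–Schmidt norm to the orthogonal projection $C^\infty$ of $C^u$ onto the operators commuting with $A$.*

(c) *If $\|C^\infty\|<\frac12$, then $\sum p_n\log n<\infty$.*

*Proof.* Let $e_W$ project onto a summand $W$ of $\beta\otimes V$, with $V$ irreducible. The partial trace of $e_W$ over $\beta$ is a scalar. So the normalized trace of $1\otimes b_Vb_V^*$ on $W$ is $q(V)$. The triangle inequality now gives (a).

It follows also that $Y=q(W)-q(V)$ is the normalized trace on $W$ of
$$b_\beta b_\beta^*+B+B^*,\qquad B=b_\beta\varpi_Vb_V^*.$$
Here $\operatorname{tr}(B^*B)\le\|C^\beta\|\,q(V)$.

(b) Harmonicity gives $\operatorname{tr}B=0$ for $\beta=u^{\otimes k}$. So $Pq=q+1$. It also gives $C^{\beta\otimes u}=\Psi(C^\beta)+C^u$ for these $\beta$, where $\Psi(T)=(\operatorname{tr}\otimes\mathrm{id})(\varpi_u^*(1\otimes T)\varpi_u)$. The map $\Psi$ is a Hilbert–Schmidt contraction whose fixed points are the operators commuting with $A$. The mean ergodic theorem applies.

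(c) Choose $k$ and $\theta<\frac12$ with $\|C^{u^{\otimes k}}\|\le\theta k$. Let $(X_j)$ be the Markov chain of $P^k$, started at $\mathbf 1$. Put $t=q(V)+R$, with $R$ large. By the above, the increment $Y$ of $q$ in one step from $V$ satisfies
$$\mathbb EY=k,\qquad\mathbb EY^2\le4\theta kt+C\sqrt t,\qquad|Y|\le C\sqrt t.$$
For small $a>0$ and large $R$, Taylor's formula gives
$$\mathbb E(t+Y)^{-a}-t^{-a}\le-ak\,(1-2(a+1)\theta)\,t^{-a-1}+Ct^{-a-3/2}\le-c\,t^{-a-1}.$$

Let $e_j=\mathbb E(q(X_j)+R)^{-a}$. By Jensen's inequality $e_j-e_{j+1}\ge ce_j^{1+1/a}$, so $e_j\le Cj^{-a}$. Also $e_j-e_{j+1}\ge c\,p_{kj}$. Hence $\sum_{n\ge N}p_n\le CN^{-a}$. ∎

The next lemma follows [CS].

**Lemma 6.3.** *If $\dim A_{\le n}\ge cn^3$ for all $n$, then $\sum p_n\log n<\infty$.*

*Proof.* Apply Lemma 6.2(a) to the coboundary of $\rho_n\in\ell^2$. This gives $\langle\rho_n-P_\beta\rho_n,\rho_n\rangle\le C|\beta|^2\mathcal E(\rho_n)$.

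Average over $|\beta|\le R$ with weights $d_\beta^2$ and use $\sum d_\beta^2P_\beta\rho_n=1$. The result is
$$p_{2n}\le CR^{-3}+CR^2(p_{2n}-p_{2n+2}).$$
Choosing $R$ of the order $p_{2n}^{-1/3}$ gives $p_{2n}^{5/3}\le C(p_{2n}-p_{2n+2})$. Hence $p_n\le Cn^{-3/2}$. ∎

### 6.3 The amenable case with fast decay

**Proposition 6.4.** *If $\widehat G$ is amenable and $\sum p_n\log n<\infty$, then $HD\ne\mathbb C$.*

*Proof.* *Step 1. A harmonic function on a limit graph.* We rescale as in Brody's lemma [Br]. Take $q$ as in Lemma 6.2(b). Let $M_n$ be the maximum of $|q(V)-q(V')|$ over adjacent $V,V'$ with $|V|\le n$. By Lemma 6.2(a), $M_n\le Cn$ for $n\ge1$.

The sequence $M_n$ is unbounded. Otherwise, with $\xi_n$ from Section 2.3,
$$1=|\psi(\xi_n^2Lq)|\le C\|\partial(\xi_n^2)\|_1\to0.$$
So there are $n_j\to\infty$ with $M_{n_j+j}\le2M_{n_j}$. Let $\alpha_j$ be a vertex $V$ at which $M_{n_j}$ is attained.

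The degrees in $\mathrm{Irr}$ are bounded and the transition probabilities are bounded below. So along a subsequence the pointed graphs $(\mathrm{Irr},\alpha_j)$ and their Markov kernels converge to a connected graph $\Lambda$ with a Markov kernel. Along a further subsequence, $(q-q(\alpha_j))/M_{n_j}$ converges to a non-constant, 2-Lipschitz harmonic function $\phi$ on $\Lambda$.

There are $a<a'$ such that $\{\phi<a\}$ and $\{\phi>a'\}$ are non-empty and have distance greater than $R_0+2$. If $\phi$ is unbounded, this follows from the Lipschitz bound. Otherwise it follows from the Harnack inequality for $\phi-\inf\phi$.

We work in the frame $(\alpha_j)$. For fixed $V$, the second entry $W$ of a pair stays within distance $|V|$ of $\alpha_j$. So functions on $\Lambda$, evaluated at $W$, are central equivariant functions. On them $P$ acts as the Markov operator of $\Lambda$. Subsets of $\Lambda$ define regions, by cutting them off at a slowly growing distance from $\alpha_j$.

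By Proposition 5.1 and symmetry, it suffices to verify the hypotheses of Lemma 5.2 for $U=\{\phi>a'\}$.

*Step 2. The functions $s$ and $g$.* Let $T$ be the exit time from $U$ of the chain $(X_n)$ on $\Lambda$. Put
$$s(W)=\phi(W)-a'-\mathbb E_W[(\phi(X_T)-a')1_{T<\infty}].$$
This function vanishes outside $U$. On $U$ it is harmonic and lies between $\phi-a'$ and $\phi-a'+2$. In particular it is 4-Lipschitz.

Let $\sigma$ be the normalized projection of one pair $(V_0,W_0)$ with $W_0\in U$, and let $g=\sum P_U^n\sigma$. For functions $k$ on $\Lambda$ we have $\psi(kP_U^n\sigma)=P_U^nk(W_0)$.

*Step 3. The sum $\psi(|\nabla s|^2g^2)$ is finite.* Let $R\ge1$, and define $\varphi$ by $\varphi(0)=0$ and $\varphi'(x)=(R+4-x)_+$. On $U$ we have $L\varphi(s)\ge\frac12|\nabla s|^21_{s\le R}$. Summing along the killed chain gives
$$\psi(g\,|\nabla s|^21_{s\le R})\le2\varphi(s(W_0))\le CR.\tag{6.1}$$

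For large $R$ let $U'=U\cap\{s\le R/2\}$ and $\sigma_R=\sum_n1_{U\setminus U'}PP_{U'}^n\sigma$. Then
$$g=\sum_nP^n_{U'}\sigma+\sum_nP_U^n\sigma_R.$$
The maximal inequality for the martingale $s(X_{n\wedge T})$ gives $\psi(\sigma_R)\le2s(W_0)/R$. Moreover, $\sigma_R$ is supported in $\{s\le R/2+4\}$. So by (2.2),
$$\|1_{s>R}\,g\|_\infty\le\frac CR\sum_{n\ge R/8-1}p_n.\tag{6.2}$$

Combining (6.1) and (6.2) on the sets $\{2^k<s\le2^{k+1}\}$ gives
$$\psi(|\nabla s|^2g^2)\le C+C\sum p_n\log n<\infty.$$
This says that $(\partial s)g_0$ is square-summable.

*Step 4. The cochain $s_0\partial g$ is square-summable.* The functions $k=\sum_{n<N}P_U^n\sigma$ are finitely supported. They satisfy $0\le k\le g$ and $1_ULk\le\sigma$. So $\mathcal E(k)$ and $\langle\partial k,\partial(s^2k)\rangle$ are bounded above independently of $N$.

Now $\partial(s^2k)=s_1^2\partial k+(2s_1-\partial s)(\partial s)k_0$, and $s_1$ commutes with all equivariant 1-cochains. Therefore
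$$\|s_1\partial k\|_2^2\le C+\big(2\|s_1\partial k\|_2+4\|\partial k\|_2\big)\|(\partial s)g_0\|_2 .$$
So $\|s_1\partial k\|_2$ stays bounded, and then so does $\|s_0\partial k\|_2$. Let $N\to\infty$. ∎

### 6.4 The amenable case with slow decay

**Proposition 6.5.** *If $\widehat G$ is amenable and $\sum p_n\log n=\infty$, then $G$ has an open subgroup which is a group dual.*

*Proof.* Let $\mathfrak h$ be the span of the coordinates of all finite-dimensional harmonic cocycles. It is closed under adjoints. The space $(\mathfrak h+\mathbb C)/\mathbb C\cong\mathfrak h$ is a sum of unitary modules under translation.

*Step 1. $1\le\dim\mathfrak h\le2$.* By Lemma 6.2(c), any non-zero harmonic cocycle has $C^\infty\ne0$. Its restriction to an eigenspace of $C^\infty$ with non-zero eigenvalue is non-zero and finite-dimensional. So $\mathfrak h\ne0$.

Suppose that a finite-dimensional harmonic cocycle $b$ has three independent coordinates. It vanishes on $\ker C^\infty$, which we discard. After normalization, the cocycle $b\,(C^\infty)^{-1/2}$ has limit covariance $1/\dim\mathcal H\le\frac13$. This contradicts Lemma 6.2(c).

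*Step 2. A complex coordinate.* For $f\in\mathfrak h$ the values of $\partial f$ are coefficients of a finite-dimensional unitary module, and so are bounded. By Schur orthogonality, $m$ is faithful on such coefficients. The form
$$\omega(f,g)=m\big((\partial f\cup\partial g)(Z)\big)$$
on $\mathfrak h$ is translation invariant. It is antisymmetric by Lemma 3.2(a).

It is also non-degenerate. For $f\neq0$, Lemma 3.3(b) provides a cocycle $F^\sharp$ which pairs non-trivially with $\partial f$ and takes values in a finite-dimensional unitary module of bounded functions. Subtracting a coboundary from that module makes it harmonic and does not change the pairing. It is then $\partial g$ with $g\in\mathfrak h$.

So $\dim\mathfrak h=2$, and the invariant Hermitian form $i\omega(f^*,g)$ has signature $(1,1)$. Its eigenlines, relative to an invariant inner product, are submodules. Hence $\mathfrak h$ has a basis $w,w^*$ with
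$$w_{\beta\otimes V}=w_\beta\otimes\theta_V+1\otimes w_V\tag{6.3}$$
for a $\ast$-character $\theta$ of $A$.

*Step 3. $w$, $w^*$ and $\theta$ commute.* The function $v=\theta w\theta^{-1}-w$ also satisfies (6.3) and lies in $\mathfrak h$. Let $(f,\zeta)$ be $(w,\theta)$ or $(w^*,\theta^{-1})$. Then
$$\omega(f,v)=(f\otimes\zeta v)(Z)\;m(\zeta\theta).$$
The last factor vanishes unless $\zeta=\theta^{-1}$. In that case
$$f\otimes\zeta v=f\otimes[w,\zeta]=[1\otimes w,\,f\otimes\zeta+1\otimes f]-1\otimes[w,f].$$
Both terms vanish on $Z$, because $Z_{\alpha,\beta}$ commutes with $f_{\alpha\otimes\beta}$ and has scalar partial trace. So $v=0$.

It follows that $k=[w,w^*]$ satisfies (6.3) with $\theta=1$. It has trace zero, so it lies in $\mathfrak h$. But $\operatorname{Tr}(k_Vw_V)=\operatorname{Tr}(k_Vw_V^*)=0$ for all $V$. Hence $\operatorname{Tr}(k_V^2)=0$ and $k=0$.

By (6.3), the joint eigenspaces of $(\theta,w)$ define a morphism $\pi$ from $A$ onto $\mathbb C\Gamma$. Here $\Gamma$ is a finitely generated subgroup of $\mathbb C\rtimes U(1)$.

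The scalar 2-cocycle $w^*\otimes\theta^{-1}w$ comes from $\Gamma$. Its value on $Z$ is $\omega(w^*,w)\ne0$. So $H^2(\Gamma,\mathbb C)\neq0$, and $\Gamma$ is not virtually cyclic.

*Step 4. The growth of $\Gamma$.* The coaction $(\mathrm{id}\otimes\pi)\Delta$ grades $A=\bigoplus_\gamma A^\gamma$. The dimension of $A^\gamma_{\le n}=A^\gamma\cap A_{\le n}$ is $\psi(1_\gamma1_{|V|\le n})$. Give $\Gamma$ the generating set formed by the degrees which occur in $u$.

For $\beta=u^{\otimes|\gamma|}$ we have $(1_\gamma)_\beta\ne0$ and
$$(1_\gamma1_{|\cdot|\le n+|\gamma|})_{\beta\otimes V}\ge(1_\gamma)_\beta\otimes(1_11_{|\cdot|\le n})_V.$$
So (2.1) gives
$$\dim A^\gamma_{\le n+|\gamma|}\ge\dim A^1_{\le n}.\tag{6.4}$$
By Lemma 6.3, the solvable group $\Gamma$ therefore does not grow exponentially. By the Milnor–Wolf theorem [Mi, Wo] it is virtually nilpotent. So it is finitely presented, and it grows at least quadratically.

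*Step 5. The neutral component.* Suppose that $A^1$ is infinite-dimensional. We show $\dim A^1_{\le n}\ge cn$. Then (6.4) gives cubic growth of $A$, which contradicts Lemma 6.3.

The claim is clear unless $A^1_{\le k+2}=A^1_{\le k}$ for some $k$ exceeding the lengths of the relators of $\Gamma$. In that case we argue as in [Mi]. Let $B$ be the algebra generated by $A^1_{\le k}$. For a word $\mathsf w=s_1\cdots s_n$ in the generators put $X_{\mathsf w}=A^{s_1}_{\le1}\cdots A^{s_n}_{\le1}$. Unitarity of $u$ and of its transpose in a homogeneous basis gives $1\in X_sX_{s^{-1}}$. Inserting this relation between factors shows $X_sBX_{s^{-1}}\subset B$.

So the set of words $\mathsf w$ with $X_{\mathsf w}\subset B$ is closed under products and conjugation. It contains the relators, their inverses and the words $ss^{-1}$. It is closed under free reduction and expansion, because
$$X_{\mathsf w\mathsf w'}\subset X_{\mathsf wss^{-1}\mathsf w'}\subset X_{\mathsf wss^{-1}\mathsf w^{-1}}X_{\mathsf w\mathsf w'}.$$
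Hence it contains all words which are trivial in $\Gamma$, and $A^1=B$. A finitely generated infinite-dimensional algebra grows at least linearly, which proves the claim.

Thus $\psi(1_1)=\dim A^1<\infty$, and Lemma 2.4 applies. ∎

### 6.5 Synthesis

*Proof of the main result.* Assume (1). By Lemma 2.1, $G$ is of Kac type and satisfies duality. By Lemma 2.2 the same holds for the open subgroup of Lemma 3.1. The following table covers all possibilities for that subgroup.

| Case | Proof |
|---|---|
| not amenable | Propositions 6.1 and 4.3 |
| amenable, $\sum p_n\log n<\infty$ | Propositions 6.4 and 4.3 |
| amenable, $\sum p_n\log n=\infty$ | Proposition 6.5 |

In each case $G$ has an open subgroup $\widehat\Gamma$. By Lemma 2.2(a), $\Gamma$ is a Poincaré duality group of dimension two over $\mathbb C$, and it acts trivially on $H^2(\Gamma,\mathbb C\Gamma)$.

By Bowditch's theorem [Bo], a Poincaré duality group of dimension two over a field has a subgroup of finite index which is the fundamental group of a closed aspherical surface. By the theorems of Bieberbach and Kerckhoff [Ke], $\Gamma$ then acts properly, cocompactly and isometrically on the Euclidean or the hyperbolic plane.

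The action preserves the orientation, because $H^2(\Gamma,\mathbb C\Gamma)$ is the compactly supported cohomology of the plane. Dividing by the finite kernel of the action gives a smaller open subgroup. This proves (2).

Conversely, assume (2). The cellular chain complex of the plane shows that $\widehat\Gamma$ satisfies duality. By Lemma 2.2, $G$ satisfies duality and is of Kac type. Lemma 2.1 gives (1).

Lemma 2.2(a) also gives $H^1(\widehat G)=H^1(\Gamma,\mathbb C)$. By Lemma 2.2(b), $eL^\infty(G)$ is the group von Neumann algebra of $\Gamma$, with its trace multiplied by $1/I$. So the $L^2$-Betti numbers of [Ky] are those of $\Gamma$ divided by $I$. Finally, $\beta_1^{(2)}(\Gamma)$ is the negative of the orbifold Euler characteristic.

In the situation of the corollary, $e=1$ and $\Gamma$ is torsion-free. ∎

**Remark 6.6.** By (2.1), $\psi(1_\gamma)=I$ for all $\gamma\in\Gamma$. So in dimension two all irreducible representations of $G$ have dimension at most $I$. The free easy quantum groups of [CHT, BFG] show that no such bound holds in dimension three.

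**Remark 6.7.** The trivial action on $H^2(A,A)$ is used throughout Section 3. Twisted Calabi–Yau algebras, which include the group algebras of non-orientable surfaces, are not covered by the theorem.
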